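\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{de}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The $C^r$ closing lemma for volume preserving systems]
{The $C^r$ closing lemma for high dimensional volume preserving systems:
One periodic spot is enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider volume preserving $C^r$ diffeomorphisms of a compact connected
manifold of dimension $d\ge r+2$ which have a \emph{periodic spot}, that is,
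an open set, however small, on which some iterate is the identity.

We prove that a $C^r$ small volume preserving perturbation makes any given
interior point periodic. This gives the $C^r$ closing lemma and the $C^r$
general density theorem for volume preserving diffeomorphisms of manifolds
with boundary, relative to the boundary. For instance, the $C^2$ closing lemma
holds for every compactly supported volume preserving diffeomorphism of
$\R^4$. On closed manifolds, the result applies to smooth maps with a flat
periodic point or a Diophantine torus of codimension one. We also prove a
closing lemma for divergence free vector fields when $d\ge r+3$.

The orbit is not closed near the given point. It is led to the spot, where a
slow vortex ring provides a flow box whose lateral boundary it cannot
approach. No hyperbolicity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

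Our purpose is to prove a closing lemma with $r\ge2$ derivatives for
conservative systems of dimension greater than three. The simplest case of
Theorem~\ref{main} reads as follows.

\medskip
\emph{Let $f$ be a volume preserving $C^r$ diffeomorphism of $\R^d$ with
compact support, where $1\le r\le d-2$, and let $z\in\R^d$. Arbitrarily $C^r$
close to $f$ there is a diffeomorphism of the same kind for which $z$ is
periodic.}
\medskip

The expectation that periodic orbits are dense in conservative systems goes
back to Poincar\'e \cite{Poi92}. The $C^1$ closing lemma, and the generic
density of periodic points that follows from it, were proved in
\cite{Pug67a,Pug67b}, and in the conservative categories in \cite{PR83}. The
$C^1$ techniques were later extended to pseudo-orbits in \cite{BC04}. For
$r\ge2$, the closing problem is the tenth in Smale's list \cite{Sma98}. The
example of \cite{Gut87} shows that local perturbations need not suffice, and
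\cite{Her91} shows that the statement is false for very smooth Hamiltonian
flows on certain symplectic tori.

The known positive results for conservative systems and $r\ge2$ depend on low
dimension or on a special form of the dynamics. Spectral invariants give
$C^\infty$ closing lemmas for Reeb flows in dimension three \cite{Iri15} and
for area preserving maps of surfaces \cite{AI16,CPZ21,EH21}, including
surfaces with boundary \cite{PP25}. In higher dimensions these methods have
reached only very particular Hamiltonian systems; we refer to the survey
\cite{Iri26}. The closest earlier result valid in all dimensions is
\cite{GS22}, which treats partially hyperbolic diffeomorphisms with one
dimensional center. To our knowledge, the statement above was not known for
any $r\ge2$.

Our hypothesis concerns the orbit of one arbitrarily small open set, the
periodic spot. Elsewhere the map is unrestricted, and the point to be closed
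may be separated from the spot by invariant hypersurfaces.

There are two difficulties in closing an orbit. The first is that a $C^r$
small perturbation supported in a ball of radius $\rho$ moves points by only
$o(\rho^r)$. The second is that the orbit may pass through the support many
times before it comes back to the place where it is to be closed.

A periodic spot removes the first difficulty. We can install in it a flow so
slow that crossing a fixed box takes as many iterates as we wish, and then a
small perturbation produces a displacement of order one. Obtaining large
effects from maps close to the identity is a well known idea
\cite{NRT78,BT19,BGH22}, and its combination with periodic spots, as well as
the name, is in \cite{GT10}.

The second difficulty is more serious, since we have no control on the number
or the position of the intermediate returns. The main new ingredient is the
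choice of the slow flow. We take a \emph{vortex ring}, whose core is a
thickened sphere of codimension two, and a flow box spanning the ring. The
lateral boundary of the box lies in the core, which is invariant. Hence an
orbit coming from outside either misses the box or crosses it well inside, and
two consecutive crossings can always be joined at a uniform cost.

It remains to bring the orbit to the box. Since the core does not separate the
manifold, this can be done by a perturbation that goes around it. For this
auxiliary step (Proposition~\ref{connect}) we use a count of volume in the
spirit of \cite{Kac47}. We give its proof in full, but make no claim of
priority for it. It is the only place where $r$ has to be compared with $d$.

\begin{remark}
We do not settle the closing problem for arbitrary conservative
diffeomorphisms of a closed manifold, nor for $r\ge d-1$. Our perturbations
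preserve volume, but they are in general not symplectic when the given map is.
\end{remark}

\begin{remark}
Theorem~\ref{main} places any finite set on a single periodic orbit. In this
form it cannot hold for all $r$, because invariant tori of codimension one
persist under sufficiently smooth perturbations \cite{CS90,Xia92,Yoc92} and
can separate two given points.
\end{remark}

\section{Notation, hypotheses and results}

\subsection{Some notation and three elementary facts}

Let $M$ be a compact connected smooth manifold of dimension $d$, with or
without boundary, and let $M^\circ$ be its interior. Let $\mu$ be a
probability measure on $M$ with smooth positive density. We call a chart
\emph{adapted} if in it $\mu$ is a constant multiple of Lebesgue measure.
Replacing one coordinate by the integral of the density with respect to it
makes a chart adapted, and linear rescalings keep it so.

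We denote by $\D^r$ the group of $C^r$ diffeomorphisms of $M$ preserving
$\mu$, with the $C^r$ topology. It is a completely metrizable topological
group. If $\Omega\subset M^\circ$ is open, $\G(\Omega)$ is the group of
$C^\infty$ elements of $\D^r$ with compact support in $\Omega$. A
\emph{small} diffeomorphism is one which is $C^r$ close to the identity. We
will use the following facts.

\begin{itemize}
\item[(F1)] Consider smooth divergence free vector fields, possibly time
dependent, supported in a fixed compact subset of $\Omega$. Their time one
maps belong to $\G(\Omega)$, and are small when the field is small in $C^r$.

\item[(F2)] A smooth divergence free field on a ball of an adapted chart can
be cut off outside a smaller ball and remain divergence free. Indeed, the
field corresponds to a closed $(d-1)$-form, and we multiply the primitive
given by the Poincar\'e lemma by a cut-off function. This operation is linear
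and continuous in the $C^\infty$ topology. In particular, small elements of
$\G(\Omega)$ can send a point of $\Omega$ to any nearby point, or fix it with
any derivative of determinant one close to the identity.

\item[(F3)] Let $\Omega$ be connected, let $O_1,\dots,O_q\subset\Omega$ be
disjoint open sets, and let $K_j\subset O_j$ be compact with $O_j\setminus
K_j$ connected. Then $\Omega\setminus\bigcup K_j$ is connected, because a
locally constant function on it extends to a locally constant function on
$\Omega$.
\end{itemize}

\subsection{Hypotheses on the regularity and on the map}

\begin{de}
A periodic spot of a homeomorphism $f$ is a non-empty open set $S\subset
M^\circ$ such that, for some $q\ge1$, the sets $S,f(S),\dots,f^{q-1}(S)$ are
disjoint and $f^q=\Id$ on $S$. For $E\subset S$ we write $\widehat
E=\bigcup_{j=0}^{q-1}f^j(E)$.
\end{de}

If an iterate of $f$ is the identity on a non-empty open subset of $M^\circ$,
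then $f$ has a periodic spot: take a small neighborhood of a point of that set
whose minimal period is largest.

Let $\Sp^r$ be the closure in $\D^r$ of the set of maps having a periodic
spot. Our hypotheses are:
\begin{itemize}
\item {\bf H1} The integer $r$ satisfies $1\le r\le d-2$.
\item {\bf H2} The map $f$ belongs to $\Sp^r$.
\end{itemize}

Let $F$ be either $\partial M$, when it is not empty, or a single interior
point. We denote by $\D^r_F$ the closure in $\D^r$ of the group of maps equal
to the identity near $F$. Every element of $\D^r_F$ satisfies {\bf H2}. Other
maps satisfying {\bf H2} are described in Section~\ref{examples}.

\subsection{Statement of the results}

\begin{theorem}\label{main}
Assume {\bf H1} and {\bf H2}, and let $z_1,\dots,z_k\in M^\circ$. Then every
neighborhood of $f$ in $\D^r$ contains a map $g$ with a periodic orbit passing
through $z_1,\dots,z_k$.

If $f\in\D^r_F$ and no $z_i$ lies in $F$, then $g$ can be chosen equal to the
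identity near $F$.
\end{theorem}

The statement in the introduction is the case where $M$ is a large ball and
$F=\partial M$. The corresponding general density theorem is the following.

\begin{theorem}\label{generic}
Assume {\bf H1}, and let $\mathcal B$ be one of the Baire spaces $\D^r_F$ or
$\Sp^r$. For every $f$ in a residual subset of $\mathcal B$ and every
$\ep>0$, there is a hyperbolic periodic orbit of $f$ which is $\ep$-dense in
$M$. In particular, the periodic points of $f$ are dense.
\end{theorem}

For flows we need one more dimension. Let $\mathcal X^r$ be the space of
divergence free $C^r$ vector fields on $M$ tangent to the boundary.

\begin{theorem}\label{flows}
Let $1\le r\le d-3$, let $X\in\mathcal X^r$ vanish on a non-empty open set,
and let $z_1,\dots,z_k\in M^\circ$. Then every neighborhood of $X$ in
$\mathcal X^r$ contains a field which agrees with $X$ near $\partial M$ and
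has a non-stationary closed orbit through $z_1,\dots,z_k$.
\end{theorem}

\section{Proof of Theorems~\ref{main} and~\ref{generic}}

The argument never differentiates $f$. We will prove the following result,
and deduce the two theorems from it in Section~\ref{end}.

\begin{theorem}\label{technical}
Assume {\bf H1}. Let $f$ be a homeomorphism of $M$ which preserves $\mu$ and
has a periodic spot $S$. Let $\Omega\subset M^\circ$ be a connected open set
containing $\widehat S$, and let $U_1,\dots,U_k\subset\Omega$ be non-empty and
open. Then there are arbitrarily small $\psi\in\G(\Omega)$ such that
$f\circ\psi$ has a periodic orbit meeting every $U_i$.
\end{theorem}

In adapted charts we write points as $(s,y)\in\R\times\R^{d-1}$, and we set
$e=(1,0)$.

\subsection{First step: Joining two open sets}\label{first}

\begin{prop}\label{connect}
Assume {\bf H1}. Let $f$ be a homeomorphism of $M$ preserving $\mu$, let
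$\Omega\subset M^\circ$ be open and connected, and let $U,V\subset\Omega$ be
non-empty and open. Then there are arbitrarily small $\psi\in\G(\Omega)$ such
that $(f\circ\psi)^n(U)\cap V\ne\emptyset$ for some $n\ge1$.
\end{prop}

We first join $U$ to $V$ by a perturbation which has a source of volume in $U$
and a sink in $V$. Then we send the volume back through the gaps left by the
orbit.

\subsubsection{A channel from $U$ to $V$}

Join a point of $U$ to a different point of $V$ by an embedded arc in
$\Omega$. Take tubular coordinates $(s,y)$ along the arc, make them adapted by
changing $y_1$, and rescale. We obtain a chart in $\Omega$, defined on a
neighborhood of
\[
Q=[0,L]\times[-2,2]^{d-1},\qquad L>2,
\]
in which $\mu=\kappa\,ds\,dy$ for a constant $\kappa>0$, and such that
\[
A=Q\cap\{s\le1\}\subset U,\qquad B=Q\cap\{s\ge L-1\}\subset V.
\]
Fix $u\in C_c^\infty((0,L))$ equal to $1$ on $[\frac12,L-\frac12]$, and $b\in
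C_c^\infty((-2,2)^{d-1})$ with $\int b=1$. The field
\begin{equation}\label{Y}
Y=u(s)b(y)\,\partial_s,
\end{equation}
extended by zero, has divergence $u'b$. This function is supported in the
interior of $A\cup B$, and
\begin{equation}\label{source}
\int_A u'b\,d\mu=\kappa .
\end{equation}

\subsubsection{The return flow}

For an integer $m\ge1$, we call \emph{$m$-cells} the $m^{d-1}$ open cubes of
side $1/m$ in the regular subdivision of $[0,1]^{d-1}$.

\begin{lemma}\label{return}
Suppose that $E\subset\R^{d-1}$ meets at most half of the $m$-cells. Then
there is a smooth divergence free field $W$, supported in $Q$, such that
\[
W=Y\ \text{ on }\ \big([\tfrac12,L-\tfrac12]\times E\big)\cap Q,
\qquad \|W\|_{C^r}\le Cm^r,
\]
where $C$ does not depend on $m$ or $E$.
\end{lemma}

\begin{proof}
Fix $\beta\in C_c^\infty((0,1)^{d-1})$ with $\int\beta=1$. Let $\mathcal C$ be
the set of lower corners of the cells which miss $E$, and put
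\[
w(y)=b(y)-\frac{m^{d-1}}{\#\mathcal C}\sum_{a\in\mathcal C}\beta(m(y-a)).
\]
Then $\int w=0$ and $w=b$ on $E$. The terms of the sum have disjoint supports
and the coefficient is at most $2$, so that $\|w\|_{C^r}\le Cm^r$.

Fix $\vartheta\in C_c^\infty((-2,2))$ with $\int\vartheta=1$. Starting from
$w_0=w$, define for $1\le j\le d-1$
\[
w_j=\vartheta(y_j)\int_{\R}w_{j-1}\,dy_j,\qquad
\Gamma_j=\int_{-\infty}^{y_j}(w_{j-1}-w_j)\,dy_j .
\]
Since $\int w=0$, we have $w_{d-1}=0$. Therefore
$\Gamma=(\Gamma_1,\dots,\Gamma_{d-1})$ satisfies $\dv\Gamma=w$. It has compact
support in $(-2,2)^{d-1}$, and $\|\Gamma\|_{C^r}\le C\|w\|_{C^r}$. The field
\[
W=\big(u(s)w(y),\,-u'(s)\Gamma(y)\big)
\]
has all the required properties.
\end{proof}

\subsubsection{Proof of Proposition~\ref{connect}}

For small $\delta>0$, the map
\[
P(s,y)=(s+\delta u(s)b(y),y),
\]
extended by the identity, is a diffeomorphism of $M$ with Jacobian $1+\delta
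u'b$. Put $G=f\circ P$ and $R_j=\bigcup_{i=0}^jG^i(A)$. As long as $R_j$ is
disjoint from $B$, we obtain from \eqref{source} that
\[
\mu(R_{j+1})\ge\mu(G(R_j))=\mu(P(R_j))=\mu(R_j)+\kappa\delta .
\]
Since $\mu(M)=1$, there is a least $n\ge1$ with $G^n(A)\cap B\ne\emptyset$,
and
\begin{equation}\label{time}
n\le 1/(\kappa\delta).
\end{equation}
Choose an orbit $x_0,\dots,x_n$ of $G$ with $x_0\in A$ and $x_n\in B$. By the
minimality of $n$, the points $x_1,\dots,x_{n-1}$ lie outside $A\cup B$.

Let $E$ be the set of $y$ coordinates of those among $x_1,\dots,x_{n-1}$ which
lie in $Q$. By \eqref{time}, Lemma~\ref{return} applies with
$m=\lceil(2/(\kappa\delta))^{1/(d-1)}\rceil$. Let $\psi$ be the time one map
of $\delta W$. By {\bf H1},
\[
\|\delta W\|_{C^r}\le C\delta^{1-r/(d-1)}\longrightarrow0
\qquad\text{as }\delta\to0,
\]
so that $\psi$ is as small as we wish.

Assume that $\delta\max|b|<\frac12$, and let $0<i<n$. If $x_i\notin Q$, both
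$\psi$ and $P$ fix $x_i$. If $x_i=(s,y)\in Q$, then $1<s<L-1$ and $y\in E$.
The field $W$ equals $b(y)\partial_s$ along
$[\frac12,L-\frac12]\times\{y\}$, and again $\psi(x_i)=P(x_i)$.

It follows that $(f\circ\psi)^n$ sends $\psi^{-1}(P(x_0))$ to $x_n\in V$.
Since $A$ is a compact subset of $U$, the initial point belongs to $U$ when
$\delta$ is small. \qed

\subsection{Second step: A vortex ring and its flow box}

In this section and the next we work in $\R^d$, with the nested cylinders
\begin{align*}
\Pi&=\{|s|\le2,\ |y|\le2\},& \Pi^+&=\{|s|\le3,\ |y|\le3\},\\
K&=\{|s|\le5,\ |y|\le5\},& S&=\{|s|<6,\ |y|<6\}.
\end{align*}
The last one will be identified with the periodic spot.

Let $\alpha$ be a smooth even function, equal to $1$ on $[0,3]$,
non-increasing on $[0,\infty)$ and zero on $[4,\infty)$. Put
$c(s,y)=\alpha(s)\alpha(|y|)$ and define
\begin{equation}\label{Z}
Z=\Big(c+\frac{y\cdot\nabla_yc}{d-1},\ -\frac{\partial_sc}{d-1}\,y\Big),
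\qquad H=|y|^{d-1}c .
\end{equation}
We denote by $\phi^t$ the flow of $Z$, and we call $T=\{H\ge1\}$ the
\emph{core} of the ring.

\begin{lemma}\label{ring}
The field $Z$ is smooth, divergence free and supported in $K$. Moreover:
\begin{itemize}
\item[a)] $Z=\partial_s$ on $\Pi^+$.
\item[b)] $T$ is a compact subset of $K$, invariant under $\phi^t$, and
\[
\Pi\setminus T=\{|s|\le2,\ |y|<1\}.
\]
\item[c)] $S\setminus(T\cup\Pi^+)$ is connected, and contains $\phi^t(0)$ for
all $t>3$.
\end{itemize}
\end{lemma}

\begin{proof}
The two components of $Z$ contribute
$\pm\big(\partial_sc+y\cdot\nabla_y\partial_sc/(d-1)\big)$ to the divergence,
which therefore vanishes. From
\[
\partial_sH=|y|^{d-1}\partial_sc,\qquad
y\cdot\nabla_yH=|y|^{d-1}\big((d-1)c+y\cdot\nabla_yc\big)
\]
we see that $H$ is a first integral of $Z$. Since $c=1$ on $\Pi^+$, we obtain
a) and b).

Take a point of $S\setminus(T\cup\Pi^+)$ and increase $|s|$, keeping $y$
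fixed. Along this path $H$ does not increase and we do not enter $\Pi^+$. The
path reaches the connected set $S\setminus K$, which proves the first claim of
c). Finally, on the invariant axis $y=0$ we have $H=0$ and $\dot
s=\alpha(s)$, so that the orbit of the origin has $s>3$ for $t>3$.
\end{proof}

\subsection{Third step: Steering inside the box}

Let $\tau(x)=x+\eta e$. This is the map $\phi^\eta$ as long as we remain in
$\Pi^+$. The point of the next lemma is that its constants do not depend on
the entrance and exit points.

\begin{lemma}\label{steer}
There are $\eta_0\in(0,\frac18)$ and $C>0$ with the following property. Let
$0<\eta<\eta_0$, and let $x^\pm=(s^\pm,y^\pm)$ satisfy
\begin{equation}\label{ends}
|s^-+2|\le\eta,\qquad |s^+-2|\le\eta,\qquad |y^\pm|<1 .
\end{equation}
Then there is a smooth volume preserving diffeomorphism $\sigma$ of $\R^d$
such that:
\begin{itemize}
\item[a)] $\sigma$ is supported in $\{|s|\le1,\ |y|\le2\}$ and
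$\|\sigma-\Id\|_{C^r}\le C\eta$.
\item[b)] The forward orbit of $x^-$ under $\tau\circ\sigma$ reaches $x^+$
without leaving $\{|s|\le\frac52,\ |y|\le2\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth function $\lambda(s)$, equal to $0$ for $s\le-\frac12$ and to $1$
for $s\ge\frac12$. Fix also a smooth field $\Lambda$ on $\R^{d-1}$, supported
in $|y|<2$ and equal to $y/(d-1)$ on $|y|\le1$. For $v\in\R^{d-1}$, the field
\begin{equation}\label{Theta}
\Theta_v=\frac{d-1}{d-2}\big((\dv\Lambda)\,v-D\Lambda\,v\big)
\end{equation}
is divergence free, supported in $|y|<2$, and equal to $v$ on $|y|\le1$. For
$(a,v)\in\R\times\R^{d-1}$, put
\[
\Xi_{a,v}=\big(a\lambda(s)\dv\Lambda(y),\
\lambda(s)\Theta_v(y)-a\lambda'(s)\Lambda(y)\big).
\]
This field is bounded and divergence free. It vanishes for $s\le-\frac12$ and
for $|y|\ge2$. For $s\ge\frac12$ it does not depend on $s$, and on
$\{s\ge\frac12,\ |y|\le1\}$ it is the constant $(a,v)$.

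Choose the integer $\ell$ so that $a=s^+-s^--\ell\eta$ belongs to $[0,\eta)$,
and take $v=y^+-y^-$. Let $h$ be the time one map of $\Xi_{a,v}$ and define
\[
\sigma=\tau^{-1}\circ h\circ\tau\circ h^{-1}.
\]
We choose $\eta_0$ so that $\eta_0\max|\lambda\dv\Lambda|\le\frac18$. Then, in
unit time, the flow of $\Xi_{a,v}$ changes $s$ by at most $\frac18$.

If $s\le-1$ or $|y|\ge2$, it is clear that $\sigma(s,y)=(s,y)$. If $s\ge1$,
all the trajectories involved stay in $s\ge\frac34$, where the flow commutes
with $\tau$, and again $\sigma(s,y)=(s,y)$. The expression defining $\sigma$
is smooth in $(\eta,a,v,s,y)$ and is the identity for $\eta=0$. Since
$|a|\le1$ and $|v|\le2$, the bound in a) follows by compactness.

We have $h(x^-)=x^-$, and hence
\[
(\tau\circ\sigma)^j(x^-)=h(x^-+j\eta e).
\]
For $0\le j\le\ell$, these points satisfy $|s|\le2+\eta+\frac18$ and
$|y|\le2$. The segment from $x^-+\ell\eta e$ to $x^+$ has direction vector
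$(a,v)$ and lies in $\{s\ge\frac12,\ |y|\le1\}$. Therefore $h(x^-+\ell\eta
e)=x^+$, which proves b).
\end{proof}

\subsection{Constructing the periodic orbit. Proof of
Theorem~\ref{technical}}\label{construct}

Let $q$ be the period of the spot. After shrinking the spot, we identify it
with the cylinder $S$ by an adapted chart. We take it so small that $\widehat
K$ contains none of the $U_i$, and we replace each $U_i$ by
$U_i\setminus\widehat K$. The perturbation will be a product
\[
\psi=\psi_0\circ\phi^\eta\circ\psi_1\circ\sigma,
\]
whose factors are chosen from left to right, each of them as small as we wish.

\subsubsection{An orbit segment through all the $U_i$}

By (F3), the set $\Omega_0=\Omega\setminus\widehat K$ is connected. We claim
that there are an arbitrarily small $\psi_0\in\G(\Omega_0)$, a non-empty open
set $V\subset\Omega_0$ and an integer $n\ge0$ such that:
\begin{itemize}
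\item[($*$)] for every $g$ sufficiently $C^0$ close to $f_0=f\circ\psi_0$ and
every $x\in V$, the segment $x,g(x),\dots,g^n(x)$ meets all the $U_i$ and
avoids $\widehat K$.
\end{itemize}

Since $f_0=f$ on $\widehat K$, the compact set $\widehat K$ is invariant under
$f_0$. By continuity, it is then enough to find one point of $\Omega_0$ whose
forward orbit under $f_0$ meets all the $U_i$. For $k=1$ there is nothing to
prove. If ($*$) holds for $U_1,\dots,U_{k-1}$, we apply
Proposition~\ref{connect} in $\Omega_0$ to the map $f_0$ and the sets $V$ and
$U_k$. For the perturbed map, the forward orbit of some point of $V$ meets
$U_k$, and by ($*$) it also meets $U_1,\dots,U_{k-1}$. The claim follows by
induction.

\subsubsection{Joining the box to $V$}

Fix $\eta\in(0,\eta_0)$ so small that $\phi^\eta$, and every $\sigma$ that
Lemma~\ref{steer} can produce for this $\eta$, are as small as required. We
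also ask that $f_1=f_0\circ\phi^\eta$ lies in the interior of the set of maps
allowed in ($*$). On $K$ we have $f_1^q=\phi^\eta$.

By (F3) and Lemma~\ref{ring}, the open set
\[
\Omega_1=\Omega\setminus\big(\widehat T\cup\widehat{\Pi^+}\big)
\]
is connected. It contains $V$, and it contains $f_1^{qj}(0)=\phi^{j\eta}(0)$
when $j\eta>3$. Fix such a $j$, and put $\Pi_0=\{|s|<2,\ |y|<1\}$. Choose a
ball $U\subset\Omega_1$ around $f_1^{qj}(0)$ with $f_1^{-qj}(\overline
U)\subset\Pi_0$.

Proposition~\ref{connect} gives $\psi_1\in\G(\Omega_1)$ such that
$f_2=f_1\circ\psi_1$ has an orbit going from $U$ to $V$. We take $\psi_1$ so
small that ($*$) applies to $f_2$ and $f_2^{-qj}(U)\subset\Pi_0$. Then $f_2$
has an orbit going from $\Pi_0$ to $V$.

Both $\psi_0$ and $\psi_1$ are the identity on $\widehat
T\cup\widehat{\Pi^+}$. Hence, by Lemma~\ref{ring},
\begin{equation}\label{core}
f_2(\widehat T)=\widehat T,
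\end{equation}
and, whenever $x$ and $\tau(x)$ belong to $\Pi^+$,
\begin{equation}\label{box}
f_2^i(x)=f^i(\tau(x)),\qquad 1\le i\le q .
\end{equation}
In particular $f_2^q(x)=\tau(x)$, and the intermediate iterates lie in
$\widehat K\setminus S$.

\subsubsection{Selecting an excursion}

The points of $\Pi_0$ whose forward orbit under $f_2$ meets $V$ form a
non-empty open set. By the Poincar\'e recurrence theorem, one of them returns
to $\Pi_0$ infinitely often. Let $x^*\in V$ be a point of its forward orbit.
Let $x^+$ be the last point of this orbit in $\Pi$ before $x^*$, and let $x^-$
be the first one in $\Pi$ after $x^*$. We call \emph{excursion} the orbit
segment from $x^+$ to $x^-$.

The excursion meets $\Pi$ only at its ends. By ($*$), it contains
$x^*,\dots,f_2^n(x^*)$, and so it meets every $U_i$.

Let us check that $x^\pm$ satisfy \eqref{ends}. The orbit contains a point of
$\Pi_0$, which is disjoint from $\widehat T$. By \eqref{core}, the whole orbit
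avoids $T$, and Lemma~\ref{ring} b) gives $|y^\pm|<1$. If we had
$s^+\le2-\eta$, then by \eqref{box} the orbit of $x^+$ would return to $\Pi$
without leaving $\widehat K$. This is impossible, since $x^*\notin\widehat K$.
The same argument, with \eqref{box} applied to $\tau^{-1}(x^-)$, excludes
$s^-\ge-2+\eta$.

\subsubsection{Closing the excursion}

Let $\sigma$ be given by Lemma~\ref{steer} for $x^\pm$, extended to $M$ by the
identity, and put $g=f_2\circ\sigma=f\circ\psi$.

The support of $\sigma$ is contained in $\Pi$ and does not contain $x^\pm$.
Hence the excursion is also an orbit segment of $g$, going from $x^+$ to
$x^-$. On the other hand, \eqref{box} shows that $g^q=\tau\circ\sigma$ on
$\{|s|\le\frac52,\ |y|\le2\}$. By Lemma~\ref{steer} b), the forward orbit of
$x^-$ under $g$ reaches $x^+$. Therefore the excursion is part of a periodic
orbit of $g$. \qed

\subsection{Conclusion of the proofs}\label{end}

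\subsubsection{Proof of Theorem~\ref{main}}

We may assume that the $z_i$ are distinct and that $f$ itself has a periodic
spot. Take $\Omega=M^\circ$. By (F2), there are neighborhoods $U_i$ of the
$z_i$ such that, for any choice of $z_i'\in U_i$, some $h\in\G(\Omega)$ of
prescribed smallness sends each $z_i'$ to $z_i$. Theorem~\ref{technical} gives
a small $\psi$ such that $f\circ\psi$ has a periodic orbit through points
$z_i'\in U_i$. The required map is $g=h\circ f\circ\psi\circ h^{-1}$.

If $f\in\D^r_F$, we may assume that $f$ is the identity near $F$. We then
repeat the argument with $\Omega=M^\circ\setminus F$, which is connected and
contains a spot of period one. \qed

\subsubsection{Proof of Theorem~\ref{generic}}

Let $U_1,\dots,U_k$ belong to a countable base of non-empty open sets of
$M^\circ$. The maps in $\mathcal B$ with a hyperbolic periodic orbit meeting
all the $U_i$ form an open set. It suffices to show that this set is dense.

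If $\mathcal B=\D^r_F$, we start from a map $f$ equal to the identity near
$F$, and take $\Omega=M^\circ\setminus F$. If $\mathcal B=\Sp^r$, we start
from a map $f$ with a spot $S$, choose a small closed ball $K'\subset S$, and
take $\Omega=M^\circ\setminus\widehat{K'}$. In both cases $\Omega$ is
connected, meets every $U_i$ and contains the orbit of a spot. Moreover,
$f\circ\psi\in\mathcal B$ for every $\psi\in\G(\Omega)$.

Theorem~\ref{technical} gives a periodic orbit meeting every $U_i\cap\Omega$.
By (F2), a further small perturbation near one of its points in $\Omega$ keeps
the orbit, and replaces the derivative of the return map by any nearby matrix
with the same determinant. We first make the eigenvalues simple. Since
$d\ge3$, the matrix then splits into two invariant real blocks. Multiplying
them by suitable factors close to $1$, with the determinant unchanged, we make
it hyperbolic. \qed

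\section{Proof of Theorem~\ref{flows}}

\subsection{Joining two open sets by a flow}

Let $X\in\mathcal X^r$ be arbitrary, with $1\le r\le d-3$, and let
$\Omega,U,V$ be as in Proposition~\ref{connect}. We show that adding to $X$ a
$C^r$ small divergence free field, with compact support in $\Omega$, creates
an orbit from $U$ to $V$. We keep the notation of Section~\ref{first}.

Let $\varphi^t$ be the flow of $X+\delta Y$, and put $R_t=\bigcup_{0\le t'\le
t}\varphi^{t'}(A)$. Suppose that $R_{t_1}$ is disjoint from $B$. Choose
$\Delta=t_1/N$, with $N$ so large that $\varphi^{t'}(A)$ contains
$A\cap\supp(u'b)$ for $0\le t'\le\Delta$. By Liouville's formula and
\eqref{source}, for $t+\Delta\le t_1$ we have
\[
\mu(R_{t+\Delta})\ge\mu(\varphi^\Delta(R_t))=\mu(R_t)+\kappa\delta\Delta .
\]
Hence $\kappa\delta t_1\le1$. By compactness, there is a least time
$t_*\le1/(\kappa\delta)$ at which an orbit starting in $A$ reaches $B$. Except
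for its ends, this orbit arc lies outside $A\cup B$.

Let $E$ be the set of $y$ coordinates of the points of the arc which lie in
$Q$. Divide $[0,t_*]$ into at most $mt_*+1$ intervals of length at most $1/m$.
The speed is bounded, and the chart extends beyond $Q$. So, for large $m$,
each interval contributes to $E$ a set of diameter $O(1/m)$. Thus $E$ meets at
most $C_1m/\delta$ cells, with $C_1$ independent of $m$ and $\delta$.

We can therefore apply Lemma~\ref{return} with
$m=\lceil(2C_1/\delta)^{1/(d-2)}\rceil$. Since $W=Y$ along the arc, the arc is
also an orbit of $X+\delta W$. Finally,
\[
\|\delta W\|_{C^r}\le C\delta^{1-r/(d-2)}\longrightarrow0
\qquad\text{as }\delta\to0 .
\]

\subsection{Closing the orbit}

Identify the cylinder $S$, by an adapted chart, with a small open set on which
$X$ vanishes and whose closure contains no $z_i$. Let $U_i$ be small
neighborhoods of the $z_i$, disjoint from $S$.

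The induction of Section~\ref{construct} gives a perturbation $X_0$ of $X$,
still vanishing on $K$, and a non-empty open set $V$. For all fields close to
$X_0$, the orbit arcs of a fixed duration starting in $V$ meet every $U_i$ and
avoid $K$.

Put $X_1=X_0+\eta Z$ with $\eta$ small. By Lemma~\ref{ring} c), the orbit of
the origin enters the connected set $\Omega_1=M^\circ\setminus(T\cup\Pi^+)$.
Choose a ball $U\subset\Omega_1$ whose closure is carried into $\Pi_0$ by the
backward flow of $X_1$. A sufficiently small perturbation supported in
$\Omega_1$ and joining $U$ to $V$ gives a field $X_2$ with an orbit from
$\Pi_0$ to $V$. On $T\cup\Pi^+$ we have $X_2=\eta Z$, so that $T$ is
invariant.

As before, Poincar\'e recurrence provides an excursion which meets every $U_i$
and meets $\Pi$ only at its ends. It leaves $\Pi$ at a point $(2,y^+)$ and
returns at a point $(-2,y^-)$. Since it avoids $T$, we have $|y^\pm|<1$. With
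$v=y^+-y^-$ and $\Theta_v$ as in \eqref{Theta}, define
\[
X_3=X_2+\eta\,\big(0,\lambda'(s)\Theta_v(y)\big).
\]
The added field is divergence free, has $C^r$ norm at most $C\eta$, and
vanishes on the excursion. The curve $y=y^-+\lambda(s)v$, $|s|\le2$, stays in
$|y|<1$ if we take $0\le\lambda\le1$. It is therefore an orbit of $X_3$, and
it closes the excursion.

To finish, we push $X_3$ forward by a diffeomorphism given by (F2), $C^\infty$
close to the identity, which moves the closed orbit onto the points $z_i$. All
the perturbations have compact support in $M^\circ$. \qed

\section{Examples on closed manifolds}\label{examples}

In this section we check {\bf H2} for some maps which need not have a periodic
spot themselves.

\begin{prop}\label{classes}
Let $f\in\D^r$ be of class $C^\infty$. Then $f\in\Sp^r$ in each of the
following cases.
\begin{itemize}
\item[a)] There is an interior periodic point $p$, of minimal period $q$, at
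which $f^q$ has the same $r$-jet as the identity.
\item[b)] There is a smooth, two sided, invariant torus of dimension $d-1$ in
$M^\circ$, whose sides are preserved, and on which $f$ is smoothly conjugate
to a Diophantine translation.
\item[c)] The map $f$ preserves a symplectic form whose normalized volume is
$\mu$, and has an interior periodic point whose multipliers are simple and of
modulus one.
\end{itemize}
\end{prop}

Hence, for $r\le d-2$, the $C^r$ closing lemma holds at every interior point
for all these maps. Case a) imposes only finitely many conditions on $f$. Case
b) occurs on non-empty $C^\infty$ open sets of conservative diffeomorphisms
\cite{CS90,Xia92,Yoc92}. The construction of spots in case c) is essentially
known: see \cite{GT10} for $d=2$, and \cite{BCI20} for integrable systems of
any dimension.

\subsection{Two local perturbations}

\begin{lemma}\label{paste}
Let $(\theta,z)\in\T^j\times\R^{d-j}$, $0\le j<d$, be adapted coordinates near
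$N=\{z=0\}$. Let $\Phi=\Id+O(|z|^{r+1})$ be a smooth volume preserving map
defined near $N$. For every neighborhood $O$ of $N$, there are arbitrarily
small elements of $\G(O)$ which agree with $\Phi$ near $N$.
\end{lemma}

\begin{proof}
Put $D_t(\theta,z)=(\theta,tz)$. The volume preserving maps
$D_t^{-1}\circ\Phi\circ D_t$ extend smoothly to $t=0$, and form near $N$ an
isotopy from $\Id$ to $\Phi$. Its generating field is divergence free and
$O(|z|^{r+1})$. The radial homotopy in $z$ gives a primitive of the associated
$(d-1)$-form which is $O(|z|^{r+2})$. We multiply this primitive by
$\chi(z/\rho)$, where $\chi$ is a cut-off function equal to $1$ near $0$. The
resulting divergence free field has $C^r$ norm $O(\rho)$, and its time one map
agrees with $\Phi$ near $N$.
\end{proof}

\begin{lemma}\label{spot}
Let $p$ be an interior periodic point of $f\in\D^r$, of minimal period $q$.
Suppose that, near $p$, the map $f^q$ is the time one map of a smooth
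divergence free field $X$ with $X(p)=0$. Suppose also that, on a fixed ball
around $p$, the field $X$ is the $C^\infty$ limit as $\ep\to0$ of divergence
free fields $X_\ep$ which vanish at $p$ and whose time $2\pi/\ep$ maps are the
identity near $p$. Then $f\in\Sp^r$.
\end{lemma}

\begin{proof}
Cut off $X_\ep-X$ in a fixed small ball, using (F2), and add the result to
$X$. Let $\Phi_\ep$ be the time one map of this field. Then
$\psi_\ep=f^{-q}\circ\Phi_\ep$ extends by the identity to an element of
$\G(M^\circ)$, which tends to the identity with $\ep$. Near $p$, the map
$(f\circ\psi_\ep)^q$ is the time one map of $X_\ep$. Taking $\ep=2\pi/n$, we
get $(f\circ\psi_\ep)^{qn}=\Id$ near $p$.
\end{proof}

\subsection{Proof of Proposition~\ref{classes}}

Since $\Sp^r$ is closed, we are free to make a finite number of arbitrarily
small perturbations of $f$.

\subsubsection{Flat periodic points}

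Apply Lemma~\ref{paste} with $N=\{p\}$ and $\Phi=f^{-q}$. If $\psi$ is the map
obtained, then $(f\circ\psi)^q=\Id$ near $p$.

\subsubsection{Diophantine tori}

Let $\omega_0$ be the translation vector. We claim that for every $j\ge1$
there are adapted coordinates $(\theta,z)\in\T^{d-1}\times\R$, and a
polynomial $\omega(z)$ with $\omega(0)=\omega_0$, such that
\begin{equation}\label{normal}
f(\theta,z)=\big(\theta+\omega(z)+O(z^j),\ z+O(z^{j+1})\big).
\end{equation}
For $j=1$, take tubular coordinates which linearize $f$ on the torus, and
adapt them by changing $z$. The normal derivative of $f$ on the torus is then
$1$, because $f$ preserves the volume and the sides.

Assume \eqref{normal}, and let $z^ja(\theta)$ be the leading term of the first
remainder. Denote by $\bar a$ the average of $a$. Since $\omega_0$ is
Diophantine, the equation
$\gamma(\theta+\omega_0)-\gamma(\theta)=a(\theta)-\bar a$ has a smooth
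solution. Conjugating by the time one map of the divergence free field
$\big(z^j\gamma,\,-z^{j+1}\dv\gamma/(j+1)\big)$, we bring $f$ to the form
\[
\big(\theta+\omega(z)+z^j\bar a+O(z^{j+1}),\
z+z^{j+1}\nu(\theta)+O(z^{j+2})\big).
\]
The Jacobian of this map is $1+(j+1)z^j\nu(\theta)+O(z^{j+1})$. Hence
$\nu=0$, and the claim follows by induction.

Take $j=r+1$. By Lemma~\ref{paste}, we may assume that
$f(\theta,z)=(\theta+\omega(z),z)$ near the torus. Changing $\omega$ slightly,
we may also assume that $\omega(0)$ has finite order $q$ in $\T^{d-1}$ and
that $\omega_1'(0)\ne0$. Near the origin, $f^q$ is then the time one map of
\[
X=\xi(z)\cdot\partial_\theta,\qquad \xi=q(\omega-\omega(0)).
\]

Write $\int_0^z\xi_1=\pm w(z)^2/2$ with $w$ smooth and $w'(0)\ne0$, and put
$x=\pm\theta_1/w'(z)$ and $\theta'=(\theta_2,\dots,\theta_{d-1})$. The
coordinates $(x,w,\theta')$ are adapted, and in them
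$X=w\,\partial_x+\zeta(w)\cdot\partial_{\theta'}$ with $\zeta(0)=0$. Consider
the divergence free fields
\[
X_\ep=w\,\partial_x-\ep^2x\,\partial_w
+\big(\zeta(w)-\zeta(\ep x)\big)\cdot\partial_{\theta'} .
\]
Under their flow, the pair $(\ep x,w)$ rotates uniformly with period
$2\pi/\ep$. Over one period, $\zeta(w)$ and $\zeta(\ep x)$ have the same
integral, so that $\theta'$ also returns to its initial value. We conclude by
Lemma~\ref{spot}.

\subsubsection{Elliptic periodic points}

After a small symplectic perturbation, the multipliers have no resonances of
order at most $r+2$. By the Birkhoff normal form and Lemma~\ref{paste}, we may
assume that, near the periodic point, the return map is the time one map of a
Hamiltonian $h(I)$ depending only on the actions.

Fix $I_0$ with small positive components. Changing $h$ slightly near $I_0$, we
make the torus $I=I_0$ periodic and the Hessian $D^2h(I_0)$ non-degenerate.
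Near a point of this torus, the first return map is the time one map of a
positive multiple of
\[
h(I)-h(I_0)-Dh(I_0)(I-I_0).
\]
By the Morse lemma, this Hamiltonian takes the form $\sum\pm w_i^2/2$ in
suitable variables $w=w(I)$, which we complete to canonical coordinates
$(x,w)$ centered at the point. Lemma~\ref{spot} applies to the Hamiltonian
fields of $\sum\pm(w_i^2+\ep^2x_i^2)/2$. \qed

\end{document}
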